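# Construction of inspiralling two-soliton solutions for nonlinear wave equations in dimension 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study semilinear wave equations on $\mathbb R^{3+1}$ whose solitons decay like $1/r$, the model being $\Box\phi=-\phi^7+\phi^9$. Two such solitons attract each other by Newton's law. We treat bound orbits, for which the emitted radiation changes the motion at leading order.

We construct a solution without incoming radiation in which two solitons revolve around each other infinitely often. Their distance shrinks like $|t|^{1/4}$ from the infinite past, and both the constant and the waveform are given by a quadrupole formula. We also show that large elliptic binaries can shrink and circularise according to equations of Peters–Mathews type until their size is of order one. Finally, we construct the parabolic two-solitons predicted by Kadar.

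## 1 Introduction

This paper concerns the two-body problem for solitons of
$$\Box\phi+f(\phi)=0,\qquad \Box=-\partial_t^2+\Delta,\qquad \phi:\mathbb R^{3+1}\to\mathbb R.\tag{1.1}$$
The main example is the energy supercritical nonlinearity $f(\phi)=\phi^7-\phi^9$. It has a positive radial stationary solution $W$ with a Coulomb tail $W\sim q/|x|$, so distant copies of $W$ attract like Newtonian point masses.

Kadar [Kad24b] constructed multi-solitons on hyperbolic orbits and conjectured that parabolic orbits occur too. This leaves the third kind of Kepler orbit, the bound one, which models the binaries of gravitational wave astronomy.

**Theorem 1.1 (Rough form of Theorems 1.2–1.4).** *Let $f(\phi)=\phi^7-\phi^9$.*

*a) There is a solution without incoming radiation that converges in the energy space, as $t\to-\infty$, to a sum of two solitons. They revolve infinitely often on an almost circular orbit of radius $(c_*|t|)^{1/4}$, with $c_*$ explicit.*

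*b) Every sufficiently large Kepler ellipse of a given eccentricity is the initial orbit of a two-soliton that decays by the quadrupole formula until its size is of order one.*

*c) There is a two-soliton on a parabolic orbit.*

**Overview of the introduction.** Section 1.1 reviews earlier work and Section 1.2 derives the expected rate. Precise statements and the ideas of the proof are in Section 1.3.

### 1.1 Previous works

**Multi-solitons.** For the energy critical wave equation in dimension 5, multi-solitons with distinct velocities were constructed and classified by Martel and Merle [MM16, MM25, MM26]. In dimension 3, Kadar [Kad24a, Kad24b] treated the critical equation and a class of supercritical ones. His stated motivation is the construction of spacetimes containing several black holes; see also [AK26]. In these works the solitons separate linearly in time.

For the gravitational Hartree equation, Krieger, Martel and Raphaël [KMR09] and Wu [Wu24] obtained hyperbolic and parabolic motions. Elliptic motions are treated for finite times in [Wu26].

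**Radiation reaction.** The decay of a binary through quadrupole radiation was computed formally by Peters and Mathews [PM63, Pet64]. For scalar gravity see [ST93].

The closest rigorous result we know is due to Kunze and Spohn [KS01]. They derive the dipole radiation reaction for rigid, weakly charged particles in a Maxwell field. Their time interval is a bounded number of orbital periods, over which the damping is a small correction. Multipole formulae for kinetic matter on the same time scale are proved in [BKRR06]. Soffer and Weinstein [SW99] follow radiation damping for all time, for an oscillation of fixed frequency about a static background. Hintz [Hin23] glues small black holes along a prescribed geodesic.

To our knowledge, no binary in a relativistic field theory has been followed rigorously over the time on which its orbit decays, and no inspiral from the infinite past has been constructed.

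### 1.2 Heuristic

Set
$$m=\int(\partial_1W)^2,\qquad \mu=\frac{\pi q^2}{m},\qquad c_*=\frac{1024}{15}\mu^3 .$$
Solitons at $\pm\xi$ have mass $m$ and interaction energy $-4\pi q^2/|2\xi|$, so that
$$\ddot\xi\approx F:=-\mu\,\xi/|\xi|^3 .$$
The dipole moment vanishes by symmetry. Up to a monopole term, the wave emitted in the direction $n$ is therefore $r\partial_t\phi\approx q\,\partial_t^3(n\cdot\xi)^2$.

On a circle of radius $\varrho$ this wave carries the power $\frac{256}{15}m\mu^4\varrho^{-5}$, while the orbital energy is $-m\mu/\varrho$. Balancing the two gives $\frac{d}{dt}\varrho^4=-c_*$.

In terms of the speed $\varepsilon=\varrho^{-1/2}$, the period is $\varepsilon^{-3}$ and the decay time is $\varepsilon^{-8}$. The force responsible for the decay is smaller than the Newtonian force by a factor $\varepsilon^5$.

### 1.3 Main theorems and ideas of the proof

Throughout, we assume that $(f,W)$ is *admissible*, meaning:

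- $f\in C^\infty(\mathbb R)$ and $f(s)=O(s^7)$ as $s\to0$;
- $W$ is a smooth radial solution of $\Delta W+f(W)=0$ with $|x|W\to q\neq0$;
- every solution $\psi=O(|x|^{-1})$ of $(\Delta+f'(W))\psi=0$ is a combination of the $\partial_iW$.

The ground state of $\phi^7-\phi^9$ is admissible, see Appendix A.

For a planar curve $\xi=\varrho(\cos\theta,\sin\theta,0)$ we write $v=\dot\xi$, $p=\dot\varrho$ and $w=\varrho\dot\theta$. Its Kepler energy, angular momentum, semi-latus rectum and eccentricity are given by
$$\mathsf E=\tfrac12|v|^2-\frac\mu\varrho,\qquad \mathsf J=\varrho w,\qquad \lambda=\frac{\mathsf J^2}{\mu},\qquad e^2=1+\frac{2\mathsf E\lambda}{\mu}.$$
We measure the distance to a sum of two solitons by
$$\mathbf d(t)=\|\phi(t)-W(\cdot-\xi(t))-W(\cdot+\xi(t))\|_{\dot H^1\cap L^\infty}+\|\partial_t\phi(t)\|_{L^2}.$$

**Theorem 1.2 (Inspiral).** *There are $T_*>0$, a smooth solution $\phi$ of (1.1) in $\{t-|x|<-T_*\}$ and a planar curve $\xi$ with the following properties.*

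*a) The solution $\phi$ is the retarded potential of $f(\phi)$, and $\mathbf d(t)\lesssim|t|^{-1/8}$ for $t<-T_*$.*

*b) As $t\to-\infty$,*
$$\varrho=(c_*|t|)^{1/4}\big(1+O(|t|^{-1/64})\big),\qquad \dot\theta=(\mu/\varrho^3)^{1/2}\big(1+O(|t|^{-1/64})\big).$$

*c) Let $(r,\vartheta,\varphi)$ be spherical coordinates and $u=t-r$. As $u\to-\infty$, uniformly for $r\ge|u|$,*
$$r\,\partial_t\phi=-4q\mu^{3/2}\varrho(u)^{-5/2}\sin^2\vartheta\,\sin\big(2\varphi-2\theta(u)\big)+O(|u|^{-5/8-1/64}).$$

**Theorem 1.3 (Elliptic orbits).** *There is a constant $\beta\ge\frac1{12}$, depending only on $(f,W)$, such that the following holds. Fix $e_0\in[0,1)$. For every large $\lambda_0$ there are $t_0<0$, a smooth solution $\phi$ of (1.1) on $[t_0,0]\times\mathbb R^3$ and a planar curve $\xi$ with $(\lambda,e)(t_0)=(\lambda_0,e_0)$. On $[t_0,0]$,*
$$\lambda^4\approx1+|t|,\qquad e\le\tfrac12(1+e_0),\qquad \mathbf d\lesssim\lambda^{-1/2}.$$
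*For all $t_0\le t_1\le t_2\le0$,*
$$\lambda^4\Big|_{t_1}^{t_2}=-c_*\int_{t_1}^{t_2}(1-e^2)^{3/2}\big(1+\tfrac78e^2\big)\,dt+O\big(\lambda(t_1)^{4-1/8}\big),\tag{1.2}$$
$$e^2\Big|_{t_1}^{t_2}=-\frac{c_*}{32}\int_{t_1}^{t_2}\frac{e^2(1-e^2)^{3/2}}{\lambda^4}\big(25+4\beta+(10+\beta)e^2\big)\,dt+O\big(\lambda(t_2)^{-1/8}\big).\tag{1.3}$$
*The implicit constants do not depend on $\lambda_0$.*

**Theorem 1.4 (Parabolic orbit).** *There is a smooth solution of (1.1) for $t\le0$ such that, as $t\to-\infty$, we have $\mathbf d(t)\lesssim|t|^{-1/3}$ with $\xi=(\varrho,0,0)$ and $\varrho=(9\mu/2)^{1/3}|t|^{2/3}+O(|t|^{1/3})$.*

**Remark (Comparison with general relativity).** For $\beta=\frac1{12}$, (1.2)–(1.3) are the equations of [Pet64] for equal masses, with time slowed down by a factor 6. The excess $\beta-\frac1{12}$ is due to monopole radiation.

**Remark (Scope).** Reversing time gives solutions without outgoing radiation, as in [Kad24b]. Theorem 1.4 realises the motion of [Kad24b, Conjecture 1.3] by an exact solution, with a lower order correction to the centres. We do not address the polyhomogeneity and uniqueness parts of that conjecture. All our solutions are even in $x$, and we claim neither uniqueness nor stability. The energy critical equation is excluded by its scaling resonance.

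**Ideas of the proof.** A dyadic time interval contains about $|t|^{5/8}$ revolutions. An energy estimate that loses a constant factor per revolution is therefore useless. We proceed in three steps.

First, we solve a fixed point problem on all of spacetime for the source of one soliton, in coordinates that move with it. As in [Kad24b], the model operator is that of a single static soliton. We replace the usual orthogonality condition by requiring the acceleration of the centre to equal a linear functional of the error. This moves the zero modes off the real frequency axis, and a Wiener lemma then gives estimates uniform in time. (For Wiener algebras in wave problems compare [BG14].) The resulting inverse is not causal, which takes care of the unstable modes of $W$.

Second, we never compute the radiation reaction force. We prove Newton's law with relative error $\varepsilon^{5/4}$, which determines the waveform to leading order. Exact conservation of energy and angular momentum then gives the slow evolution. This is a rigorous form of the balance argument of [Pet64].

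Third, the conservation laws are only available at a fixed point, so they cannot provide an invariant set. We add an external force that confines the orbit and vanishes on the region where the orbit should be. A one-dimensional topological argument, in the spirit of [CMM11], selects a fixed point for which this force stays switched off on the interval of interest.

### 1.4 Outline of the paper

Section 2 collects estimates for retarded potentials, and Section 3 inverts the model operator. Section 4 constructs solutions with an external force. Section 5 proves the balance laws. Section 6 removes the force and proves the theorems.

## 2 Geometric set up and notation

### 2.1 Scales and norms

A *scale function* is a smooth nonincreasing function $D:\mathbb R\to[D_0,\infty)$ with $|\dot D|\lesssim D^{-1/2}$. We put $\varepsilon=D^{-1/2}$, evaluated at time $t$ unless stated otherwise. Since $\varepsilon$ is nondecreasing, a bound by a power of $\varepsilon(t)$ is available at all earlier times too.

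The constant $D_0$ is large and is chosen last. Implicit constants in the proofs do not depend on it, and $o(1)$ refers to $D_0\to\infty$.

Fix $N=200$. A curve $\xi$, with $v=\dot\xi$ and $a=\ddot\xi$, is *slow* if
$$|\xi|\approx D,\qquad |v|\lesssim\varepsilon,\qquad |a|\lesssim\varepsilon^4,\qquad |\partial_t^ja|\lesssim\varepsilon^5\quad(1\le j\le N).\tag{2.1}$$

Let $|g|_k(t,y)$ be the $H^k$ norm of $g$ on the unit ball of $\mathbb R^4$ centred at $(t,y)$. The space $\mathcal X^{k,s,\kappa}$ has the norm
$$\|g\|_{k,s,\kappa}=\sup_{t,y}\ \varepsilon^{-\kappa}\langle y\rangle^{-s}|g|_k .$$
Recall that $H^3(\mathbb R^4)\subset L^\infty$. Interpolation on unit balls gives, for $0\le\kappa\le6$,
$$|g|\lesssim\varepsilon^\kappa\langle y\rangle^s\ \text{ and }\ |g|_{N-1}\lesssim\langle y\rangle^s\quad\Longrightarrow\quad |g|_4\lesssim\varepsilon^{\kappa-1/4}\langle y\rangle^s .\tag{2.2}$$

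The odd part of $g$ in $y$ is denoted by $g^{\rm odd}$. We set $V=f'(W)=O(\langle y\rangle^{-6})$. Note that $\int f(W)=4\pi q$ and $W=q/|y|+O(|y|^{-5})$, with corresponding bounds for derivatives.

### 2.2 Retarded potentials

Let $\xi$ be slow. For $Y=Rn$ with $|n|=1$, define $\tau(t,Y)>0$ and the unit vector $\nu$ by
$$\tau\nu=Y+\xi(t)-\xi(t-\tau),$$
and put $v_*=v(t-\tau)$. The retarded solution of $-\Box\phi=S(t,x-\xi(t))$ is $\phi(t,x)=(KS)(t,x-\xi(t))$, where
$$KS(t,y)=\int k(t,y-y')\,S\big(t-\tau(t,y-y'),y'\big)\,dy',\qquad k=\frac1{4\pi\tau(1-\nu\cdot v_*)} .$$
We write $K_0$ and $k_0=1/(4\pi R)$ for the case of a constant curve. For $c:\mathbb R\to\mathbb R^3$, set
$$k_v=\frac1{4\pi\sqrt{(1-|v|^2)R^2+(v\cdot Y)^2}},\qquad k^c=-\frac{n}{4\pi R^2}\cdot\int_0^Rs\,c(t-s)\,ds .$$

**Lemma 2.1.** *We have $|\tau-R|\lesssim\varepsilon R$, $|\partial_{t,Y}\tau|\lesssim1$ and*
$$|k-k_0|\lesssim\frac\varepsilon R,\qquad|k-k_v|\lesssim\varepsilon^4,\qquad|\partial_tk|\lesssim\frac{\varepsilon^4}R,\qquad|\nabla(k-k_0)|\lesssim\frac{\varepsilon^2}{R^2}+\frac{\varepsilon^4}R .\tag{2.3}$$
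*Moreover, there are smooth even functions $c_{ij}$ on the sphere such that*
$$k=k_v+k^a+c_{ij}(n)v_ia_j+O(\varepsilon^6\langle R\rangle).\tag{2.4}$$

*Proof.* The bounds for $\tau$ follow from its definition. Let $\bar v=\int_0^1v(t-s\tau)\,ds$. Then $\Theta=\tau/R$ solves $\Theta=|n+\Theta\bar v|$, and
$$4\pi Rk=H(n,\bar v,v_*):=\big(\Theta-(n+\Theta\bar v)\cdot v_*\big)^{-1}.$$
The function $H$ is smooth for small velocities and is unchanged when all three arguments change sign. It satisfies
$$H(n,v,v)=4\pi Rk_v,\qquad H=1+n\cdot(v_*-\bar v)+O(|\bar v|^2+|v_*|^2).$$
The differences $\bar v-v$ and $v_*-v$ are $O(\varepsilon^4R)$, and the first derivatives of $\bar v$ and $v_*$ are $O(\varepsilon^4)$. This gives (2.3).

For (2.4), expand $H$ to first order at $(n,v,v)$. The remainder is $O(\varepsilon^8R^2)$. The coefficients of $\bar v-v$ and $v_*-v$ have the form $\mp n+(\text{linear in }v)+O(\varepsilon^2)$, and the $O(\varepsilon^2)$ parts contribute $O(\varepsilon^6R)$. In the parts linear in $v$ we insert
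$$\bar v-v=-\tfrac12Ra+O(\varepsilon^5R\langle R\rangle),\qquad v_*-v=-Ra+O(\varepsilon^5R\langle R\rangle).$$

The remaining term is $n\cdot(v_*-\bar v)=G(\tau)$, where $G(\tau)=-\tau^{-1}n\cdot\int_0^\tau s\,a(t-s)\,ds$. We have
$$G(R)=4\pi Rk^a,\qquad G'(s)=-\tfrac12n\cdot a+O(\varepsilon^5s),\qquad\tau-R=R\,n\cdot v+O(\varepsilon^2R\langle R\rangle).$$
Hence $G(\tau)=G(R)-\frac R2(n\cdot a)(n\cdot v)+O(\varepsilon^6R\langle R\rangle)$. Dividing by $4\pi R$ gives (2.4). The terms bilinear in $(v,a)$ are even in $n$ by the symmetry of $H$. ∎

**Lemma 2.2.** *Suppose that $|v|\le\frac12$ and that the derivatives of $\xi$ of orders $1,\dots,k+1$ are bounded. Then $K:\mathcal X^{k,-4,\kappa}\to\mathcal X^{k+1,0,\kappa}$ is bounded for $\kappa\ge0$.*

*Proof.* Split $S$ smoothly into pieces supported near the points $(j,y')\in\mathbb Z\times\mathbb Z^3$. The shear $x=y+\xi(t)$ preserves local $H^{k+1}$ norms. By the energy and Sobolev inequalities, the potential of one piece has $H^{k+1}$ norm $\lesssim\varepsilon(j)^\kappa\langle y'\rangle^{-4}\|S\|_{k,-4,\kappa}$ on every unit ball.

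The world lines are uniformly timelike. By the strong Huygens principle, for each $y'$ only boundedly many $j$ influence the ball around $(t,y)$, and these satisfy $j\le t+C$. It remains to sum over $y'$. ∎

## 3 Linear theory

For bounded $c:\mathbb R\to\mathbb R^3$ let $Ac=k^c*f(W)$, where the convolution is in $y$. By (2.4), $Aa$ is the part of $Kf(W)$ that is linear in $\xi$. Integrating by parts in the definition of $k^c$ gives
$$A\ddot c=c\cdot\nabla W-K_0(Vc\cdot\nabla W).\tag{3.1}$$
For constant $c$ we have $k^c=-n\cdot c/8\pi$. In this case $Ac$ is bounded, $\nabla Ac=O(\langle y\rangle^{-1})$ and $-\Delta Ac=c\cdot\nabla W$.

Let $Z$ be the product of $\nabla W$ with a radial function in $C_c^\infty(\mathbb R^3)$, normalised by $\int Z_j\partial_iW=-m\delta_{ij}$. Let $\mathfrak m\in C_c^\infty(\mathbb R)$ have integral 1 and nonnegative Fourier transform. Define
$$\ell\eta(t)=-\frac1m\iint\mathfrak m(t-s)Z(y)\eta(s,y)\,dy\,ds,\qquad T\eta=K_0(V\eta)+A\ell\eta .$$
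Then $\ell(c\cdot\nabla W)=\mathfrak m*c$, and $\ell$ annihilates even functions. The operator $T$ commutes with time translations and with orthogonal maps of $y$. By Lemma 2.2, it maps $\mathcal X^{k,2,\kappa}$ to $\mathcal X^{k+1,0,\kappa}$.

**Lemma 3.1.** *If $\zeta,g\in\mathcal X^{0,2,0}$ are independent of time and $\zeta=T\zeta+g$, then*
$$m\,\ell\zeta=-\int g\,\nabla f(W).$$
*In particular, $\ell\zeta$ is the $j$-th basis vector if $g=my_j/(4\pi q)$ or $g=K_0Z_j$.*

*Proof.* The function $\zeta'=T\zeta$ is bounded, has gradient $O(\langle y\rangle^{-1})$, and solves
$$(-\Delta-V)\zeta'=Vg+\ell\zeta\cdot\nabla W.$$
Pair this equation with $\nabla W=O(\langle y\rangle^{-2})$. The boundary terms vanish, which gives the formula. For the two examples, use $\int f(W)=4\pi q$ and $f(W)=-\Delta W$. ∎

**Proposition 3.2.** *For $0\le k\le N$ and $0\le\kappa\le6$, the operator $I-T$ is invertible on $\mathcal X^{k,2,\kappa}$, uniformly in $D_0$.*

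*Proof.* *Step 1: there are no real frequencies.* Suppose that $\eta=e^{i\omega t}\zeta(y)\in\mathcal X^{0,2,0}$ solves $\eta=T\eta$, with $\omega\in\mathbb R$.

Let $\omega=0$. Lemma 3.1 gives $\ell\zeta=0$, so $\zeta=K_0(V\zeta)=O(\langle y\rangle^{-1})$. By admissibility, $\zeta=c\cdot\nabla W$, and then $c=\ell\zeta=0$.

Let $\omega\ne0$ and put $c=-\omega^{-2}\ell\eta$, so that $\ddot c=\ell\eta$. By (3.1), $\eta'=\eta-c\cdot\nabla W$ solves $\eta'=K_0(V\eta')$. Each spherical harmonic component of $|y|\eta'$ solves a real radial equation, is regular at the origin, and is asymptotic to a multiple of $e^{i\omega(t-|y|)}$. Its Wronskian with its complex conjugate is constant and vanishes at the origin. So the multiple is zero, and the component vanishes.

Hence $\eta=c\cdot\nabla W$ and $-\omega^2c=\ell\eta=\hat{\mathfrak m}(\omega)c$. Since $\hat{\mathfrak m}\ge0$, we get $c=0$.

*Step 2: the case $k=\kappa=0$.* Cutting time into unit intervals identifies $\mathcal X^{0,2,0}$ with $\ell^\infty(\mathbb Z;\mathcal B)$, where $\mathcal B$ consists of restrictions to $[0,1)\times\mathbb R^3$. Then $T$ is convolution with operators $T_j$ on $\mathcal B$, which vanish for $j<-C$. By Minkowski's inequality, for large $j$,
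$$\|T_j\|\lesssim\sup_y\,\langle y\rangle^{-2}\Big(\frac1j\int_{||y-y'|-j|\le C}\frac{dy'}{\langle y'\rangle^4}+j\int_{|y-y'|\ge j-C}\frac{|f(W(y'))|}{|y-y'|^2}\,dy'\Big)\lesssim j^{-3}.$$
For the last inequality, treat $|y|\le j/2$ and $|y|\ge j/2$ separately.

Each $T_j$ gains both a derivative and a weight, so it is compact. Thus $I-\sum_jT_je^{-ij\omega}$ is invertible as soon as it is injective. An element of its kernel extends to a solution of $\eta=T\eta$ with $\eta(t+1)=e^{i\omega}\eta(t)$. All Fourier components of $\eta$ in time vanish by Step 1, so $\eta=0$.

The Bochner–Phillips theorem [BP42] states that an absolutely summable sequence in a Banach algebra has an absolutely summable convolution inverse if its Fourier series is invertible at every point. Hence $I-T$ is invertible.

*Step 3: weights and derivatives.* The function $\varepsilon$ is nondecreasing and $|\partial_t\log\varepsilon|\lesssim D_0^{-3/2}$. Conjugating $T$ by the weights $\varepsilon(j)^\kappa$ therefore changes it by an operator of norm
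$$\lesssim D_0^{-3/2}\sum_j|j|\,\|T_j\|=o(1).$$
This proves the case $k=0$. The general case follows by iterating $\eta=T\eta+g$. ∎

## 4 Non-linear theory

### 4.1 Confining the orbit

Let $\mathcal A$ be the set of $b\in W^{N,\infty}(\mathbb R;\mathbb R^3)$ with $b_3=0$ and $|\partial_t^jb|\le\varepsilon^5$ for $0\le j\le N$. A *steering* assigns to each $(b,s)\in\mathcal A\times[-1,1]$ a planar curve $\xi$ and an external force $h(t)$ such that
$$\ddot\xi=F+h+b,\qquad|\xi|\approx D,\qquad|v|\lesssim\varepsilon,\qquad|h|\lesssim\varepsilon^4,\qquad|\partial_t^jF|+|\partial_t^jh|\lesssim\varepsilon^7\tag{4.1}$$
for $1\le j\le N$. We require $(\xi,v,h)$ to depend continuously on $(b,s)$ for locally uniform convergence. Note that (4.1) implies that $\xi$ is slow. We use two steerings.

**Bound orbits.** Take $D^4=D_0^4\,\mathfrak d(t/D_0^4)$, where $\mathfrak d$ is a fixed smooth nonincreasing function, equal to $2-t$ for $t\le0$ and to $1$ for large $t$. Thus
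$$D^4=2D_0^4+|t|\qquad(t\le0).\tag{4.2}$$
Let $e_1=\frac12(1+e_0)$, and let $\gamma\ge2$ be a constant depending only on $e_1$, to be fixed in Section 6. The *good region* is
$$\mathcal G=\{\mathsf J>0,\ \ e<e_1,\ \ (3\gamma)^{-1}<\lambda^4/D^4<3\gamma\}.$$
Given a large $\lambda_0$, fix an initial position and velocity with elements $(\lambda_0,e_0)$ and $\mathsf J>0$. We impose them at the time $t_0(s)<0$ defined by
$$\lambda_0^4/D(t_0)^4=(2\gamma)^s.\tag{4.3}$$

**Lemma 4.1.** *There is a steering with these initial conditions, and with constants independent of $\lambda_0$, such that $h=0$ whenever the orbit lies in $\mathcal G$.*

*Proof.* Put $X=\big(\log(\varrho/D),\ p/(\varepsilon^3\varrho),\ \log(\lambda/D)\big)$, and choose $B$ with $\mathcal G\subset\{|X|<B\}$. Let $F^\pm$ be the acceleration with radial and tangential components
$$\varepsilon^6\varrho\,(X_2^2-X_1\mp X_2)-\mu\lambda/\varrho^3\qquad\text{and}\qquad\mp\varepsilon^3X_3\,\mathsf J/(2\varrho).$$
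If $\ddot\xi=F^\pm+b$ and $X$ is bounded, then up to errors $O(\varepsilon^4)$,
$$\dot X_1=\varepsilon^3X_2,\qquad\dot X_2=-\varepsilon^3(X_1\pm X_2),\qquad\dot X_3=\mp\varepsilon^3X_3 .$$
Consequently $\mathcal L_\pm=|X|^2\pm X_1X_2$ satisfies $\pm\dot{\mathcal L}_\pm\le-\varepsilon^3\mathcal L_\pm+O(\varepsilon^4)$.

Let $h$ be $F^\pm-F$ multiplied by a smooth function of $X$ that vanishes for $|X|\le B$ and equals 1 for $|X|\ge2B$. We take the upper sign for $t\ge t_0$ and the lower sign for $t<t_0$. The switch is harmless because $h=0$ near $t_0$.

On the level set $\mathcal L_\pm=6B^2$ we have $|X|\ge2B$, so the orbit cannot reach this set in the respective time direction. Hence it is global and $|X|\le4B$.

Both $F$ and $h$ are $\varepsilon^4$ times smooth functions of $(X,\theta)$. By induction, the time derivatives of $(X,\theta)$ of orders $1,\dots,N$ are $O(\varepsilon^3)$. This gives (4.1). Continuity follows from continuous dependence for ordinary differential equations. ∎

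**The parabolic orbit.** Take $D=D_0\,\mathfrak d(t/D_0^{3/2})$, where now $\mathfrak d\ge1$ is smooth, nonincreasing and eventually constant, with
$$\dot{\mathfrak d}=-(2\mu/\mathfrak d)^{1/2}\ \text{ for }t\le0,\qquad\ddot{\mathfrak d}\le3\mu/\mathfrak d^2\ \text{ everywhere}.$$
Such a function exists, because a repulsion $2\mu/\mathfrak d^2$ stops the fall at $2/3$ of the radius at which it starts to act.

In this case we restrict $\mathcal A$ to $b_2=0$ and ignore $s$. We set $\xi=(D+\delta,0,0)$ and $h=(\ddot D+\mu D^{-2},0,0)$, so that $h=0$ for $t\le0$. The equation in (4.1) becomes
$$\ddot\delta=\mu D^{-2}-\mu(D+\delta)^{-2}+b_1 .$$
We have $\partial_t^2D^{1/2}\le\frac32\mu D^{-5/2}$, so $\pm CD^{1/2}$ are super- and subsolutions for a large constant $C$. Hence there is a solution with
$$|\delta|\lesssim D^{1/2}.\tag{4.4}$$
The difference of two such solutions has convex modulus and sublinear growth, and it solves $\ddot\delta=c(t)\delta$ with $c>0$. It therefore vanishes.

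Uniqueness implies continuous dependence on $b$. Since $|\ddot\delta|\lesssim\varepsilon^5$, interpolation gives $|\dot\delta|\lesssim\varepsilon^2$, and (4.1) follows.

### 4.2 The fixed point map

Fix one of the two steerings. Let $\mathcal C$ be the set of pairs $(\sigma,b)$ with $b\in\mathcal A$, $\|\sigma\|_{N,-4,0}\le1$ and
$$\langle y\rangle^4|\sigma|\le\varepsilon^{7/4},\qquad\langle y\rangle^4|\partial_t\sigma|\le\varepsilon^{19/4},\qquad\langle y\rangle^4|\sigma^{\rm odd}|\le\varepsilon^{15/4}.\tag{4.5}$$
We require $\sigma$ to be even in $y_3$, and in the parabolic case also in $y_2$. All constructions below respect these symmetries. The set $\mathcal C$ is convex, and compact for locally uniform convergence.

Let $\chi_0$ be smooth, with $\chi_0=1$ on $[0,\frac12]$ and $\chi_0(z)+\chi_0(1/z)=1$. Put
$$\chi=\chi_0\Big(\frac{|y|}{|y+2\xi|}\Big),\qquad\tilde\chi=\chi_0\Big(\frac{|y|}{4|y+2\xi|}\Big).$$
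Both cutoffs equal 1 for $|y|\le|\xi|/2$, and their time derivatives are $O(\varepsilon^3)$. Moreover $\tilde\chi=1$ on $\operatorname{supp}\chi$, and $|y+2\xi|\gtrsim D+|y|$ on $\operatorname{supp}\tilde\chi$.

Given $(\sigma,b)\in\mathcal C$ and $s\in[-1,1]$, take $(\xi,h)$ from the steering and define
$$S=f(W)+\sigma,\qquad U=KS,\qquad M(t,y)=U(t,-y-2\xi(t)),\qquad\eta=U-W+\tilde\chi M .$$
Here $U$ is the field of one soliton and $M$ is the field of its mirror image. Next, set
$$\mathcal N_0=\chi f(W+\eta)-f(W)-V\eta,\qquad\mathcal N=\mathcal N_0+h\cdot Z,$$
$$g=\eta-K_0\sigma-Aa+K_0\mathcal N,\qquad\tilde\eta=(I-T)^{-1}g,$$
$$\Phi_s(\sigma,b)=(\tilde\sigma,\tilde b):=\big(V\tilde\eta+\mathcal N,\ \ \ell\tilde\eta-F-h\big).$$

**Proposition 4.2.** *For large $D_0$, $\Phi$ is a continuous map from $\mathcal C\times[-1,1]$ to $\mathcal C$. Moreover, there are fixed even functions $\psi_{ij}(y),\psi_0(y)=O(\langle y\rangle^2)$ such that*
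$$|\tilde\sigma|\lesssim\frac{\varepsilon^2}{\langle y\rangle^4},\qquad\Big|\partial_t\tilde\sigma-V\partial_t\Big(v_iv_j\psi_{ij}+\frac{\psi_0}{|\xi|}\Big)\Big|\lesssim\frac{\varepsilon^{21/4}}{\langle y\rangle^4},\qquad|\tilde b|\lesssim\varepsilon^{21/4}.\tag{4.6}$$
*The matrix $\int V\psi_{ij}$ is a multiple of the identity.*

*Proof.* *Step 1: pointwise bounds.* For $j=1,2$ we have $|y|^{-j}*\langle y\rangle^{-4}\lesssim\langle y\rangle^{-j}$. With (2.3) and (4.5), this gives
$$|U-W|\lesssim\min\Big(\frac\varepsilon{\langle y\rangle},\varepsilon^{7/4}\Big),\qquad|\partial_tU|\lesssim\frac{\varepsilon^4}{\langle y\rangle},\qquad|\nabla(U-W)|\lesssim\frac{\varepsilon^{7/4}}{\langle y\rangle^2}+\frac{\varepsilon^4}{\langle y\rangle}.\tag{4.7}$$
Also $U=k_v*S(t)+O(\varepsilon^4)$, so $|U^{\rm odd}|\lesssim\varepsilon^{15/4}$. It follows that
$$|\eta|\lesssim\min(\varepsilon^{7/4},\langle y\rangle^{-1}),\qquad|\partial_t\eta|\lesssim\varepsilon^4,\qquad|\eta^{\rm odd}|\lesssim\varepsilon^{15/4}\langle y\rangle\ \text{ for }|y|\le|\xi|/2 .\tag{4.8}$$

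*Step 2: top order.* Interpolation gives $\|\sigma\|_{N-1,-4,0}=o(1)$. By Lemma 2.2, $K\sigma$ and $K_0\sigma$ are $o(1)$ in $\mathcal X^{N,0,0}$.

The functions $Kf(W)-W$ and $\tilde\chi\,(Kf(W))(t,-y-2\xi)$ are $O(\varepsilon^2)$ and bounded in $\mathcal X^{N+1,0,0}$. Hence they are $o(1)$ in $\mathcal X^{N,0,0}$, and so is $\eta$. The same holds for $Aa$, by (2.1).

Moser's inequality and (4.8) give $|\mathcal N_0|_N\lesssim\langle y\rangle^{-6}$ everywhere. On balls where $\chi=1$ we also have $|\mathcal N_0|_N\lesssim|\eta|_N$. Thus $\|\mathcal N\|_{N,-4,0}=o(1)$ and $\|g\|_{N,0,0}=o(1)$. Proposition 3.2 now yields $\|\tilde\sigma\|_{N,-4,0}=o(1)$.

*Step 3: expansion of $g$.* Call a function $g'$ *negligible* if
$$|g'|_N\lesssim\langle y\rangle^2,\qquad|g'|\lesssim\varepsilon^3\langle y\rangle^2,\qquad|\partial_tg'|+|g'^{\,\rm odd}|\lesssim\varepsilon^{11/2}\langle y\rangle^2 .$$
The first condition is immediate for every term below. Given this condition, (2.2) shows that any function of size $O(\varepsilon^{23/4}\langle y\rangle^2)$ is negligible. We treat the five terms of
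$$g=(K-K_0)\sigma+(Kf(W)-W-Aa)+\tilde\chi M+K_0\mathcal N_0+K_0(h\cdot Z).$$

(i) By Lemma 2.1 and (4.5),
$$(K-K_0)\sigma=(k_v-k_0)*\sigma(t)+O(\varepsilon^4\varepsilon^{7/4}+\varepsilon\,\varepsilon^{19/4}).$$
The kernel $k_v-k_0$ is even and $O(\varepsilon^2/R)$, and its time derivative is $O(\varepsilon^5/R)$. So this term is negligible.

(ii) By (2.4),
$$Kf(W)-W-Aa=(k_v-k_0)*f(W)+v_ia_j\,c_{ij}*f(W)+O(\varepsilon^6\langle y\rangle).$$
The middle term is even and $O(\varepsilon^5)$, with time derivative $O(\varepsilon^6)$. Expanding $k_v$ in $v$, we obtain $v_iv_jP_{ij}(y)$ plus a negligible function. Here $P_{ij}$ is a fixed symmetric tensor which is smooth, bounded, even and equivariant under rotations.

(iii) For $|y|\le|\xi|/2$, (4.7) gives
$$M(t,0)=\frac q{2|\xi|}+O(\varepsilon^3),\qquad\nabla M=\frac{mF}{4\pi q}+O(\varepsilon^{23/4}\langle y\rangle),$$
$$\partial_tM=2v\cdot\nabla M+O(\varepsilon^6)=\partial_t\frac q{2|\xi|}+O(\varepsilon^6\langle y\rangle).$$
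For $|y|\ge|\xi|/2$, each of $\tilde\chi M$, $1/|\xi|$ and $F\cdot y$ is $O(\varepsilon^6\langle y\rangle^2)$, and so are their time derivatives. Hence $\tilde\chi M-\frac q{2|\xi|}-\frac m{4\pi q}F\cdot y$ is negligible.

(iv) For $|y|\le|\xi|/2$, Taylor's formula gives
$$|\mathcal N_0|\lesssim\langle y\rangle^{-5}\sup\eta^2,\qquad|\partial_t\mathcal N_0|+|\mathcal N_0^{\rm odd}|\lesssim\langle y\rangle^{-5}\big(|\partial_t\eta|+|\eta^{\rm odd}|\big)\sup|\eta| .$$
For $|y|\ge|\xi|/2$ we have $|\mathcal N_0|\lesssim\langle y\rangle^{-7}$ and $|\partial_t\mathcal N_0|\lesssim\varepsilon^4\langle y\rangle^{-6}$. By (4.8), we get everywhere
$$|\mathcal N_0|\lesssim\varepsilon^{7/2}\langle y\rangle^{-4},\qquad|\partial_t\mathcal N_0|+|\mathcal N_0^{\rm odd}|\lesssim\varepsilon^{11/2}\langle y\rangle^{-4}.\tag{4.9}$$
So $K_0\mathcal N_0$ is negligible.

(v) Finally, $K_0(h\cdot Z)=h\cdot K_0Z+O(\varepsilon^7)$.

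Summing up,
$$g=v_iv_jP_{ij}+\frac q{2|\xi|}+\frac m{4\pi q}F\cdot y+h\cdot K_0Z+\text{negligible}.$$

*Step 4: inversion.* Let $\psi_{ij},\psi_0,\psi_j',\psi_j''$ be the images under $(I-T)^{-1}$ of $P_{ij}$, $q/2$, $my_j/(4\pi q)$, $K_0Z_j$. They are independent of time. The first two are even and the last two are odd. By rotation invariance, $\int V\psi_{ij}$ is a multiple of the identity.

For any such $\psi$ and any scalar function $c(t)$, the definition of $T$ gives
$$|T(c\psi)-cT\psi|\lesssim\langle y\rangle\sup_{t'\le t+C}|\dot c(t')| .$$
The time derivative of this commutator obeys the same bound with $\ddot c$ in place of $\dot c$. For $c=v_iv_j$ and $c=1/|\xi|$, we have $\dot c=O(\varepsilon^5)$ and $\ddot c=O(\varepsilon^6)$, and the commutator is even. For $c=F_j$ and $c=h_j$, both derivatives are $O(\varepsilon^7)$. In all cases the commutator is negligible. Therefore
$$\tilde\eta=v_iv_j\psi_{ij}+\frac{\psi_0}{|\xi|}+F_j\psi_j'+h_j\psi_j''+\eta_*,$$
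where $(I-T)\eta_*$ is negligible.

Apply (2.2) and Proposition 3.2 to $(I-T)\eta_*$, to its time derivative and to its odd part. This gives
$$|\eta_*|\lesssim\varepsilon^{11/4}\langle y\rangle^2,\qquad|\partial_t\eta_*|+|\eta_*^{\rm odd}|\lesssim\varepsilon^{21/4}\langle y\rangle^2 .$$
Together with (4.9), we obtain the first two bounds in (4.6). We also obtain (4.5) for $\tilde\sigma$, with a factor $O(\varepsilon^{1/4})$ to spare.

By Lemma 3.1,
$$\tilde b=\mathfrak m*(F+h)-(F+h)+\ell\eta_*^{\rm odd}.$$
Hence $|\partial_t^j\tilde b|\lesssim\varepsilon^{21/4}$ for $0\le j\le N$, and $(\tilde\sigma,\tilde b)\in\mathcal C$.

*Step 5: continuity.* Consider a convergent sequence in $\mathcal C\times[-1,1]$. By dominated convergence, the corresponding $g$ and $\mathcal N$ converge locally uniformly. The functions $\tilde\eta$ are bounded in $\mathcal X^{N,2,0}$, and each of their limit points solves the limiting linear equation. This solution is unique by Proposition 3.2. ∎

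**Corollary 4.3.** *At a fixed point of $\Phi_s$, the function $\phi(t,x)=U(t,x-\xi)+U(t,-x-\xi)$ is smooth and is the retarded solution of*
$$-\Box\phi=f(\phi)+h\cdot Z(x-\xi)+h\cdot Z(-x-\xi).\tag{4.10}$$
*Moreover, $(\sigma,b)$ satisfies (4.6), and $|S|\lesssim\langle y\rangle^{-7}$, $|\partial_tS|\lesssim\langle y\rangle^{-6}$.*

*Proof.* At a fixed point we have $\ell\tilde\eta=a$ and $\sigma=V\tilde\eta+\mathcal N$. Hence
$$\tilde\eta=K_0(V\tilde\eta)+Aa+g=\eta,\qquad S=\chi f(W+\eta)+h\cdot Z .$$
The bounds for $S$ follow from (4.8). On $\operatorname{supp}\chi$ we have $W+\eta=\phi(t,\xi+y)$. Since $\chi(t,x-\xi)+\chi(t,-x-\xi)=1$, we obtain (4.10).

All derivatives of $a=\ell\eta$ are bounded, hence so are those of $h$. Smoothness follows by iterating Lemma 2.2. ∎

## 5 Conservation laws

In this section $\phi$ is as in Corollary 4.3. We write $r=|x|$, $n=x/r$, $u=t-r$ and $\Omega=x_1\partial_2-x_2\partial_1$.

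### 5.1 The far field

**Lemma 5.1.** *Evaluate $D$, $\varepsilon$ and all orbital quantities at time $u$. For $r\ge CD$,*
$$|\partial_{t,x}\phi|\lesssim\frac{\varepsilon^5}r+\frac1{r^2},\qquad|\Omega\phi|\lesssim\frac\varepsilon r+\frac D{r^2}.\tag{5.1}$$
*Suppose in addition that $r\ge\varepsilon^{-11/2}$ and that $h=0$ on $[u-CD,u+CD]$. Put $\alpha=\varphi-\theta$. Then, with a constant $\beta_0$ depending only on $(f,W)$,*
$$r\partial_t\phi=-\frac{q\mu}{\varrho^2}\Big(\sin^2\vartheta\,\big(2p\cos^2\alpha+4w\sin2\alpha\big)+\beta_0p\Big)+O(\varepsilon^{21/4}),\tag{5.2}$$
$$r\Omega\phi=2q\sin^2\vartheta\,\Big(\big(\tfrac\mu\varrho+w^2-p^2\big)\sin2\alpha+2pw\cos2\alpha\Big)+O(\varepsilon^3),\tag{5.3}$$
*and $r\partial_r\phi=-r\partial_t\phi+O(\varepsilon^{11/2})$.*

*Proof.* We have $\phi(t,x)=\phi_+(t,x)+\phi_+(t,-x)$, where
$$\phi_+=\int\frac{\Lambda\,S(t',y')}{4\pi\tau}\,dy' .$$
Here $x'=y'+\xi(t')$, and the retarded time $t'$ is defined by $\tau=t-t'=|x-x'|$. Further, $\nu=(x-x')/\tau$ and $\Lambda=(1-\nu\cdot v(t'))^{-1}$.

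One computes $\partial_tt'=\Lambda$ and $\nabla t'=-\Lambda\nu$. Put $\mathcal R=\Lambda^2\partial_t\sigma+\Lambda^3S\,\nu\cdot a$, evaluated at $(t',y')$. For any vector $z$,
$$4\pi\,\partial_t\phi_+=\int\Big(\frac{\mathcal R}\tau+O\Big(\frac{|S|}{\tau^2}\Big)\Big)dy',$$
$$4\pi\,z\cdot\nabla\phi_+=\int\Big(-\frac{(z\cdot\nu)\mathcal R}\tau+\frac{\Lambda^2S\,z\cdot v(t')}{\tau^2}+O\Big(\frac{|z\cdot\nu||S|}{\tau^2}\Big)\Big)dy'.$$
For $\Omega$ we take $z=rn'$, where $n'=(0,0,1)\times n$. Then $z\cdot\nu=-r\,n'\cdot x'/\tau$. Since $|t'-u|\le|x'|$, we have $|x'|\lesssim|y'|+D$.

By Corollary 4.3, $|\mathcal R|\lesssim\langle y'\rangle^{-6}$ and $|S|\lesssim\langle y'\rangle^{-7}$. Also $\tau\approx|x-\xi(t)-y'|$, and $\tau\approx r$ when $|y'|\ll r$. The region $|y'|\ge D$ therefore contributes $O(\varepsilon^6/r)$ to $\partial_{t,x}\phi_+$ and $O(\varepsilon^4/r)$ to $\Omega\phi_+$.

For $|y'|\le D$ we have $|t'-u|\lesssim D$ and $|\mathcal R|\lesssim\varepsilon^4\langle y'\rangle^{-4}$. Moreover, $\tau/r-1$ and $\nu-n$ are $O(D/r)$. Hence $\nabla\phi_+=-n\,\partial_t\phi_++O(r^{-2}+\varepsilon^6/r)$, and
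$$r\partial_t\phi_+=\frac1{4\pi}\int_{|y'|\le D}\mathcal R\,dy'+O(r^{-1}+\varepsilon^6),\tag{5.4}$$
$$r\Omega\phi_+=\frac1{4\pi}\int_{|y'|\le D}\big((n'\cdot x')\mathcal R+\Lambda^2S\,n'\cdot v(t')\big)\,dy'+O(D/r+\varepsilon^4).\tag{5.5}$$
By (4.1) and (4.6), the right side of (5.4) equals $q\,n\cdot(F+h)+O(\varepsilon^5+r^{-1})$. Its leading term is odd in $n$, so it cancels in $\phi$. This proves (5.1) and the statement about $\partial_r\phi$.

Now make the additional assumptions. From $\tau=r-n\cdot x'+O(D^2/r)$ we get
$$t'-u=n\cdot\xi+O(\langle y'\rangle+\varepsilon^{-1}).$$
Since $|b|\lesssim\varepsilon^{21/4}$ and $|\ddot F|\lesssim\varepsilon^{10}$,
$$a(t')=F+(n\cdot\xi)\dot F+O(\varepsilon^{21/4}+\varepsilon^7\langle y'\rangle),\qquad v(t')=v+(n\cdot\xi)F+O(\varepsilon^3+\varepsilon^4\langle y'\rangle).$$
In addition, $\Lambda=1+n\cdot v+O(\varepsilon^2)$ and $S=f(W)+O(\varepsilon^2\langle y'\rangle^{-4})$.

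Next, $\partial_t|v|^2$ and $\partial_t\varrho^{-1}$ at time $t'$ are constant multiples of $p/\varrho^2$, up to errors $O(\varepsilon^6)$. By (4.6), there is therefore a constant $\beta_0$ with
$$\frac1{2\pi}\int_{|y'|\le D}\partial_t\sigma(t',y')\,dy'=-\frac{\beta_0q\mu p}{\varrho^2}+O(\varepsilon^{21/4}).$$
Insert these expansions into (5.4) and (5.5), and add the expressions for $n$ and $-n$. We find
$$r\partial_t\phi=2q\big((n\cdot\xi)(n\cdot\dot F)+3(n\cdot v)(n\cdot F)\big)-\beta_0q\mu p\varrho^{-2}+O(\varepsilon^{21/4}),$$
$$r\Omega\phi=2q\big((n'\cdot\xi)(n\cdot F)+(n\cdot\xi)(n'\cdot F)+2(n\cdot v)(n'\cdot v)\big)+O(\varepsilon^3).$$
These are (5.2) and (5.3), because $n'=\partial_\alpha n$ and
$$n\cdot\xi=\varrho\sin\vartheta\cos\alpha,\qquad n\cdot v=\sin\vartheta\,(p\cos\alpha+w\sin\alpha),$$
$$n\cdot\dot F=\mu\varrho^{-3}\sin\vartheta\,(2p\cos\alpha-w\sin\alpha).\qquad∎$$

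### 5.2 Energy and angular momentum

Define
$$E_R=\int_{r<R}\Big(\tfrac12|\partial_{t,x}\phi|^2-\int_0^\phi f\Big)dx,\qquad J_R=-\int_{r<R}\partial_t\phi\,\Omega\phi\,dx,$$
and let $E[W]$ be the energy of $W$.

**Lemma 5.2.** *For $t\le0$ we have $\mathbf d(t)\lesssim\varepsilon$. In the case of bound orbits and $R\approx\varepsilon^{-11/2}$, we also have*
$$E_R=2E[W]+2m\mathsf E+O(\varepsilon^{9/4}),\qquad J_R=2m\mathsf J+O(1).\tag{5.6}$$

*Proof.* Put $W_\pm=W(x\mp\xi)$ and $\phi_*=\phi-W_+-W_-$. Let $R\approx\varepsilon^{-11/2}$. By (4.7), $|\phi_*|\lesssim\varepsilon^{7/4}$ and $|\phi_*|\lesssim\varepsilon\sum_\pm\langle x\mp\xi\rangle^{-1}$. Moreover,
$$\|\nabla\phi_*\|_{L^2(r<R)}+\|\partial_t\phi+v\cdot\nabla W_+-v\cdot\nabla W_-\|_{L^2(r<R)}\lesssim\varepsilon^{7/4}+\varepsilon^4R^{1/2}\lesssim\varepsilon^{5/4}.\tag{5.7}$$
For $r\ge R$ we may use (5.1), since $D(t-r)\le D(t)+C\varepsilon r$. For both scale functions,
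$$\int_{r>R}|\partial_{t,x}\phi|^2\lesssim R^{-1}+\int_{-\infty}^t\varepsilon^{10}\lesssim\varepsilon^2 .$$
This proves $\mathbf d\lesssim\varepsilon$.

By (5.7), the kinetic part of $E_R$ is $m|v|^2+O(\varepsilon^{9/4})$. We expand the remaining part around $W_++W_-$. After integration by parts, the term linear in $\phi_*$ is
$$\int_{r<R}\big(f(W_+)+f(W_-)-f(W_++W_-)\big)\phi_*+O(\varepsilon/R)=O(\varepsilon^{15/4}).$$
The higher order terms are $O(\varepsilon^{5/2})$. The energy of $W_++W_-$ in the ball is
$$2E[W]-\int f(W_+)W_-+O(\varepsilon^4)=2E[W]-2m\mu/\varrho+O(\varepsilon^4).$$
This gives the first formula in (5.6).

By (5.1), the region $CD\le r\le R$ contributes $O(1)$ to $J_R$. In the region $r\le CD$, (4.7) gives
$$\partial_t\phi=-\sum_\pm\pm v\cdot\nabla W_\pm+O_{L^2}(\varepsilon^{11/4}),\qquad\Omega\phi=\sum_\pm\pm\big((0,0,1)\times\xi\big)\cdot\nabla W_\pm+O_{L^2}(D\varepsilon^{7/4}).$$
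Since $\int|\nabla W_+||\nabla W_-|\lesssim D^{-1}$, this region contributes $2m\mathsf J+O(1)$. ∎

### 5.3 The balance law

Set
$$\beta=\frac{15}{256\pi}\int_{S^2}(2n_1^2+\beta_0)^2 .$$
The minimum over $\beta_0$ is attained at $\beta_0=-\frac23$ and equals $\frac1{12}$. So $\beta\ge\frac1{12}$.

**Proposition 5.3.** *Consider the steering of Lemma 4.1. Suppose that the orbit lies in $\mathcal G$ on $[t_1,t_2]\subset(-\infty,0]$, and that $D(t_1)\le2D(t_2)$. Then (1.2) and (1.3) hold.*

*Proof.* *Step 1: fluxes.* Let $\varepsilon=\varepsilon(t_1)$ and $R=2\varepsilon^{-11/2}$. By (4.2), $t_2-t_1\lesssim\varepsilon^{-8}$. On this interval $h=0$, so $\phi$ solves (1.1), and
$$\dot E_R=\int_{r=R}\partial_t\phi\,\partial_r\phi,\qquad\dot J_R=-\int_{r=R}\partial_r\phi\,\Omega\phi .$$
The expansions (5.2) and (5.3) apply when $u=t-R$ lies in $[t_1+CD,t_2-CD]$. This excludes a set of times of length $O(R)$. On that set, the two fluxes are $O(\varepsilon^{10})$ and $O(\varepsilon^6)$ by (5.1).

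Now use (5.6), the relation $\pi q^2=m\mu$, and $\int_{S^2}\sin^4\vartheta\sin^22\alpha=16\pi/15$. We obtain
$$\mathsf E\Big|_{t_1}^{t_2}=-\int_{t_1}^{t_2}P_E\,dt+O(\varepsilon^{9/4}),\qquad\mathsf J\Big|_{t_1}^{t_2}=-\int_{t_1}^{t_2}P_J\,dt+O(\varepsilon^{-3/4}),\tag{5.8}$$
where
$$P_E=\frac{128\mu^3}{15\varrho^4}\,(w^2+\beta p^2),\qquad P_J=\frac{32\mu^2w}{15\varrho^2}\Big(\frac{2\mu}\varrho+2w^2-p^2\Big).$$
Both errors are of order $\varepsilon^{1/4}$ relative to $\mathsf E$ and $\mathsf J$.

*Step 2: averaging.* Rescale length by $D$ and time by $\varepsilon^{-3}$. Then $\ddot\xi=F+b$ becomes an $O(\varepsilon^{5/4})$ perturbation of Kepler's equation, on a compact set of ellipses. By Gronwall's inequality, over one period the orbit stays $O(\varepsilon^{5/4})$-close to its osculating ellipse.

Summing over periods, we may replace $P_E$ and $P_J$ in (5.8) by their time averages $\bar P_E$ and $\bar P_J$ over the osculating ellipse. The last, incomplete period has length $O(\varepsilon^{-3})$ and is absorbed in the errors.

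On an ellipse, with $\theta$ measured from the pericentre,
$$\frac\lambda\varrho=1+e\cos\theta,\qquad w=\sqrt{\mu/\lambda}\,(1+e\cos\theta),\qquad p=\sqrt{\mu/\lambda}\;e\sin\theta .$$
The normalised time measure is $(1-e^2)^{3/2}(1+e\cos\theta)^{-2}\,d\theta/2\pi$. With $\Gamma=c_*(1-e^2)^{3/2}/(8\lambda^4)$, this gives
$$\bar P_E=\frac{\Gamma\mu}\lambda\Big(1+3e^2+\tfrac38e^4+\beta\big(\tfrac12e^2+\tfrac18e^4\big)\Big),\qquad\bar P_J=\Gamma\,\mathsf J\big(1+\tfrac78e^2\big).$$

*Step 3: change of variables.* By the averaged form of (5.8) on subintervals, the $C^1$ functions
$$\mathsf E(t_1)-\int_{t_1}^t\bar P_E\qquad\text{and}\qquad\mathsf J(t_1)-\int_{t_1}^t\bar P_J$$
agree with $\mathsf E(t)$ and $\mathsf J(t)$ up to relative errors $O(\varepsilon^{1/4})$. Substitute them into $\lambda^4=\mathsf J^8/\mu^4$ and $e^2=1+2\mathsf E\mathsf J^2/\mu^2$, and apply the chain rule. The leading terms of the two derivatives are
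$$-\frac{8\lambda^4\bar P_J}{\mathsf J}\qquad\text{and}\qquad-\frac{2\lambda}\mu\bar P_E+2(1-e^2)\frac{\bar P_J}{\mathsf J}.$$
These are the right sides of (1.2) and (1.3). Since $\varepsilon^{1/4}\approx\lambda^{-1/8}$, the errors are as stated. ∎

## 6 Dyadic iteration and proof of the main theorems

*Proof of Theorem 1.3.* Choose $\gamma\ge2$ such that
$$\frac2\gamma\le c_*(1-e^2)^{3/2}\big(1+\tfrac78e^2\big)\le\frac\gamma2\qquad\text{for }e\le e_1.\tag{6.1}$$
We use the steering of Lemma 4.1. For $(\sigma,b,s)\in\mathcal C\times[-1,1]$, let $I$ be the set of $t\in[t_0,0]$ such that the orbit lies in $\mathcal G$ on all of $[t_0,t]$. Let $\mathcal O_\pm$ be the set of triples for which
$$\pm\log(\lambda^4/D^4)>\log\gamma\quad\text{at some time in }I.$$
These two sets are open. By (4.3), $\mathcal O_\pm$ contains every triple with $s=\pm1$.

Choose continuous functions $\Psi_\pm\ge0$ that are positive exactly on $\mathcal O_\pm$. Let $\Pi$ be the nearest point projection of $\mathbb R$ onto $[-1,1]$. By Proposition 4.2 and the Schauder–Tychonoff theorem, the map
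$$(\sigma,b,s)\mapsto\big(\Phi_s(\sigma,b),\ \Pi(s-\Psi_++\Psi_-)\big)$$
has a fixed point. We show that $I=[t_0,0]$ at this fixed point.

*Step 1: summation.* Let $t_1\le t_2$ lie in $I$. Divide $[t_1,t_2]$ into intervals on which $D$ halves, and apply Proposition 5.3 to each. The errors form geometric series, so (1.2) and (1.3) hold for $t_1,t_2$. In particular,
$$e(t)^2\le e_0^2+CD(t)^{-1/8}\qquad(t\in I).\tag{6.2}$$

*Step 2: the fixed point is not in both $\mathcal O_+$ and $\mathcal O_-$.* Write $D_i=D(t_i)$, so that $t_2-t_1=D_1^4-D_2^4$ by (4.2). If $\lambda(t_1)^4>\gamma D_1^4$, then (1.2) and (6.1) give
$$\lambda(t_2)^4\ge\gamma D_1^4-\tfrac\gamma2(D_1^4-D_2^4)-o(1)D_1^4\ge\tfrac\gamma2D_2^4\ge\gamma^{-1}D_2^4 .$$
If instead $\lambda(t_1)^4<\gamma^{-1}D_1^4$, then
$$\lambda(t_2)^4\le\gamma^{-1}D_1^4-\tfrac2\gamma(D_1^4-D_2^4)+o(1)D_1^4\le\tfrac2\gamma D_2^4\le\gamma D_2^4 .$$
So once one threshold has been crossed, the other cannot be crossed later in $I$.

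*Step 3: the fixed point is in neither set.* Suppose it lies in $\mathcal O_+$. By Step 2, $\Psi_+>0=\Psi_-$. The equation $s=\Pi(s-\Psi_+)$ then forces $s=-1$, so the point lies in $\mathcal O_-$. This is a contradiction. The case of $\mathcal O_-$ is symmetric.

Thus $\gamma^{-1}\le\lambda^4/D^4\le\gamma$ on $I$. By (6.2), $e$ stays a fixed distance below $e_1$ if $D_0$ is large. The orbit therefore never reaches the boundary of $\mathcal G$, and $I=[t_0,0]$.

On this interval $h=0$, so $\phi$ solves (1.1). The bound for $\mathbf d$ is Lemma 5.2. The constant $D_0$ has been fixed in terms of $e_0$ alone, which completes the proof. ∎

*Proof of Theorem 1.2.* Apply the preceding proof with $e_0=0$ and a sequence $\lambda_0\to\infty$. Then $t_0\to-\infty$, while $D$, $\mathcal C$ and all constants stay the same.

Along a subsequence, $\sigma$, $\xi$, $h$ and $\phi$ converge locally uniformly, together with their first two derivatives. The limit is the retarded solution of (4.10), with $h=0$ for $t\le0$. It is smooth by the argument of Corollary 4.3, and it inherits the estimates of Section 5 as well as (1.2) and (6.2).

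The forcing is supported in $\{t\ge0,\ |x|\le CD_0\}$. So for large $T_*$, the limit $\phi$ solves (1.1) in $\{t-|x|<-T_*\}$. This region contains the causal past of each of its points, so $\phi$ is the retarded potential of $f(\phi)$ there. With Lemma 5.2, this proves a).

By (6.2), $e\lesssim D^{-1/16}\approx|t|^{-1/64}$. Taking $t_2=0$ in (1.2) gives
$$\lambda^4=c_*|t|+O(|t|^{1-1/32}).$$
Moreover $\varrho=\lambda(1+O(e))$, $w=(\mu/\varrho)^{1/2}(1+O(e))$ and $p=O(e\varepsilon)$. This proves b). Part c) follows from (5.2), because $r\ge|u|\gg\varepsilon(u)^{-11/2}$. ∎

*Proof of Theorem 1.4.* Use the parabolic steering, and take a fixed point of $\Phi$ by Proposition 4.2 and the Schauder–Tychonoff theorem. Since $h=0$ for $t\le0$, Corollary 4.3 gives a solution of (1.1) there.

For $t\le0$ we have $D=(9\mu/2)^{1/3}(t_*-t)^{2/3}$ with a constant $t_*>0$. The claims follow from (4.4) and Lemma 5.2. ∎

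## Appendix A. The model nonlinearity

Let $f(\phi)=\phi^7-\phi^9$. By the zero mass theorem of Berestycki and Lions [BL83], there is a radial decreasing solution $0<W<1$ in $\dot H^1$ which minimises $\int|\nabla W|^2$ for a fixed value of the potential energy. It decays like $|x|^{-1}$, with $4\pi q=\int f(W)>0$.

Lewin and Rota Nodari [LR20] show that the $L^2$ kernel of $L=-\Delta-f'(W)$ is spanned by the $\partial_iW$. Non-radial components of a decaying solution of $L\psi=0$ are $O(|x|^{-2})$, and so lie in $L^2$. For completeness, we exclude a nonzero radial solution $\psi=O(|x|^{-1})$.

Since $W$ minimises under one constraint, $L$ has at most one negative eigenvalue. By Sturm's theorem, $\psi$ changes sign at most once. Pair $\psi$ with
$$LW=-6W^7+8W^9,\qquad L(x\cdot\nabla W)=2W^7-2W^9 .$$
This gives $\int\psi W^7=\int\psi W^9=0$. So $\psi$ changes sign at exactly one radius $r_0$, and
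$$\int\psi\,W^7\big(W^2-W(r_0)^2\big)=0.$$
The integrand has one sign and is not identically zero, which is a contradiction.
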